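\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\per}{per}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{center}
{\Large\bf Rational curves on hyperk\"ahler manifolds\\[2mm]
and Runge approximation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $(M,\Omega)$ be a projective hyperk\"ahler manifold with
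$\dim_\C M\geq4$ and $b_2\geq5$. Assume that the periods of $\Omega$ are
dense in $\C$. We prove that every holomorphic map to $M$ defined near a
proper compact subset of $\C P^1$ is a uniform limit of rational curves.
The condition on the periods is also necessary. In particular, rational
curves are dense in all jet spaces of $M$, although $M$ is not uniruled.
The proof starts from a smooth sphere which is locally holomorphic after
a degenerate twistorial deformation, and imitates this deformation inside
$M$ by attaching holomorphic discs.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Smooth sections and their periods}

Bogomolov, D\'eev and Verbitsky \cite{BDV} proved that a smooth section
$\sigma$ of a Lagrangian fibration $\pi$ becomes holomorphic when the
symplectic form $\Omega$ is replaced by $\Omega-\pi^*\sigma^*\Omega$.
This is a degenerate twistorial deformation. There is a local analogue for
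curves. Write $\Omega=da\wedge d\theta+\omega$ in Darboux coordinates
$(a,\theta,y)$, where $\omega$ involves only $y$. A graph
$(a,\theta(a),y(a))$ with $y$ holomorphic and $\theta$ smooth is
holomorphic for the form
$\Omega-\frac{\partial\theta}{\partial\bar a}\,da\wedge d\bar a$.

In this paper we obtain the same effect without deforming the manifold.
We replace $\theta$ by a meromorphic function with many poles of small
residue, cut the poles out, and close each hole by a holomorphic disc.
By Stokes' formula, this can work only if the integral of $\theta\,da$
around each pole is close to a period of $\Omega$.

\begin{definition}
We say that $(M,\Omega)$ has {\bf dense periods} if the homomorphism
$\per\colon H_2(M,\Z)\to\C$, $e\mapsto\int_e\Omega$, has dense image.
\end{definition}

By Kronecker's theorem, this means that the plane spanned by
$\operatorname{Re}\Omega$ and $\operatorname{Im}\Omega$ in $H^2(M,\R)$
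contains no nonzero rational class. In a polarized period domain it fails
only on a countable union of totally real submanifolds.

\subsection{Rational curves on hyperk\"ahler manifolds}

All hyperk\"ahler manifolds below are compact and of maximal holonomy.
Rational curves do not cover such a manifold, but in the projective case
they are expected to be plentiful. Every projective K3 surface contains
infinitely many \cite{CGL}, and on a very general one they are dense in
the classical topology \cite{CL}. For uniruled divisors in higher
dimension, see \cite{CMP}. Approximation of a given holomorphic map by
rational curves is a much stronger property. It has been studied when
there are many free rational curves \cite{Go,BW}; for approximation by
non-compact curves, see \cite{AF}. We show that it holds with no free
curves at all, and that its only obstruction is cohomological.

\begin{theorem}\label{main}
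Let $(M,\Omega)$ be a projective hyperk\"ahler manifold with
$\dim_\C M=2n\geq4$ and $b_2(M)\geq5$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every compact $K\subsetneq\PP^1$, every holomorphic map
from a neighbourhood of $K$ to $M$ is a uniform limit on $K$ of
holomorphic maps $\PP^1\to M$.
\item[(ii)] $M$ has dense periods.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). For small $c,\epsilon$, consider the annulus
$(a,\theta,y)=(c/z,\epsilon z,0)$, $|z|\approx1$, in a Darboux ball.
The core circle of an approximating rational curve bounds a holomorphic
disc, on which $\Omega$ vanishes. It also bounds a disc in the ball,
over which the integral of $\Omega$ is close to $2\pi i c\epsilon$.
So the closure of the group of periods contains a neighbourhood of $0$,
which gives (ii). The converse is proved in Section \ref{runge}.
\end{proof}

Taking $K$ to be a disc, we see that on every such manifold with dense
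periods the rational curves are dense in the classical topology, and so
are their jets of every order.

The proof uses the recent preprints on the SYZ conjecture, the base of a
Lagrangian fibration and its multiple fibers, quoted in Theorem
\ref{known}. On one Lagrangian fibration $M_0$ we construct finitely many
families of curves with cylindrical ends (Section \ref{model}). On every
small deformation of $M_0$, chains of these curves close up an end
whenever a period condition holds (Section \ref{chains}). By Ratner's
theorem, $M$ is itself such a deformation (Section \ref{ratner}).

Several ideas come from elsewhere. The use of Ratner's theorem is due to
Verbitsky \cite{V2}. The grafting of many small teeth follows Donaldson
\cite{Do} and Gournay \cite{Go}. The inductive choice of a chain is
modelled on the blenders of Bonatti and D\'\i az \cite{BD}. The passage to
a large multiple in Proposition \ref{links} resembles Green's density
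argument for Noether--Lefschetz loci.

The construction needs $n\geq2$, and says nothing when $b_2\leq4$. We do
not know whether (i) holds for discs $K$ when the periods are not dense.

\section{Curves with cylindrical ends}\label{model}

We write $(\,,)$ for the Beauville--Bogomolov--Fujiki form, and use it to
embed $H_2:=H_2(M,\Z)/\text{torsion}$ in $H^2(M,\Q)$. We use the global
Torelli theorem in the following form \cite{V1,Ma}. The monodromy group
has finite index in $O(H^2(M,\Z))$. A parallel transport operator which
is a Hodge isometry and takes a K\"ahler class to a K\"ahler class is
induced by an isomorphism.

\subsection{The model fibration}

\begin{theorem}\label{known}
Let $M_0$ be a projective hyperk\"ahler manifold, and $\ell\ne0$ a nef
integral class with $(\ell,\ell)=0$.
\begin{enumerate}
\item[(a)] A multiple of $\ell$ defines a Lagrangian fibration
$\pi\colon M_0\to\PP^n$. It is equidimensional and has no multiple fibers
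in codimension one. The kernel of the restriction of $H^2(M_0,\Q)$ to a
smooth fiber is $\ell^\perp$.
\item[(b)] If $\psi$ is a parabolic automorphism fixing $\ell$, then a
power of $\psi$ acts on the smooth fibers by translations. The
coordinates of the translation vector in a basis of the period lattice
(the Betti map) give a local diffeomorphism to $\R^{2n}$ near a general
point of the base.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), see \cite{EM,OA1} (existence), \cite{OA2} (the base),
\cite{KOS,KV} (multiple fibers) and \cite{Mat}. For (b), see \cite{AC}.
\end{proof}

\begin{proposition}\label{M0}
The manifold $M$ has a projective deformation $M_0$ with $\pi$ and $\psi$
as above, such that $\psi$ is symplectic and the preimage of every prime
divisor of $\PP^n$ is reduced and irreducible.
\end{proposition}

\begin{proof}
By \cite{AV}, the K\"ahler cones of the marked manifolds with a given
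period are the chambers cut out by the MBM classes of type $(1,1)$, and
primitive MBM classes have square at least $-C$ for some $C$.
Since $b_2\geq5$, there is a primitive isotropic class $\ell$. Choose
$\tau\in\ell^\perp$, primitive modulo $\ell$, with $(\tau,\tau)<-C$.
Take a period whose N\'eron--Severi lattice has signature $(1,2)$ and
contains $\ell$ and $\tau$. No MBM class of type $(1,1)$ is orthogonal to
$\ell$. Hence no wall meets the horoball $C(x,\ell)^2<(x,x)$. Let $M_0$
be the model whose K\"ahler cone contains this horoball. Up to sign,
$\ell$ is nef. A power of the Eichler transvection defined by $\ell,\tau$
is a monodromy operator fixing $\Omega$ and the horoball, so it is
induced by an automorphism $\psi$.

A reducible preimage of a prime divisor would have a component of
negative square orthogonal to $\ell$. Its class would be proportional to
an MBM class. Reducedness now follows from Theorem \ref{known}.
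\end{proof}

Let $\Delta\subset\PP^n$ be a hypersurface containing the critical values.
Let $M^\circ$ be the set where $\pi$ is a submersion, with the preimage of
$\operatorname{Sing}\Delta$ removed. The complements of $M^\circ$ and of
$\pi(M^\circ)$ have codimension at least two. Call a line {\bf general}
if it lies in $\pi(M^\circ)$ and is transversal to $\Delta$. For such a
line $L$, the map $\pi_1(L\setminus\Delta)\to\pi_1(\PP^n\setminus\Delta)$
is onto.

A covector $\alpha\in T_b^*\PP^n$ acts on $\pi^{-1}(b)$ by the time-one
Hamiltonian flow, which we call {\bf translation}. This identifies the
vertical tangent bundle of $M^\circ$ with $\pi^*T^*\PP^n$. Outside $\Delta$
the stabilizers form a local system $\Lambda$ of closed holomorphic
1-forms. The torus spanned by $\gamma,\lambda\in\Lambda$ has class
$\langle\gamma,\lambda\rangle\ell$, where $\langle\,,\rangle$ is a nonzero
rational multiple of the polarization. In particular,
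$\langle\gamma,i\gamma\rangle\ne0$ for $\gamma\neq0$.

\subsection{Ends, fluxes and smooth lifts}\label{ends}

A Lagrangian section over a ball $B\subset\PP^n\setminus\Delta$ gives a
symplectic local biholomorphism $T^*B\to M_0$. For
$0\ne\gamma\in\Lambda$ it factors through the {\bf tube} $T^*B/\Z\gamma$.
We write maps to the tube in the form
\begin{equation}\label{loop}
\zeta\mapsto\Big(b(\zeta),\ \beta(\zeta)+
\frac{\log\zeta}{2\pi i}\,\gamma(b(\zeta))\Big).
\end{equation}

\begin{definition}
A map from a punctured sphere to $M_0$ has an {\bf end with residue}
$\gamma$ at a puncture if it has the form \eqref{loop} there, with
$(b,\beta)$ holomorphic across the puncture. The lift to the tube is part
of the data. The value of $(b,\beta)$ at the puncture is the {\bf state}
of the end. The end is an {\bf input} if the puncture is $\zeta=0$, and
an {\bf output} if it is $\zeta=\infty$.
\end{definition}

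For each tube, fix a disc in $M_0$ bounding one loop \eqref{loop},
oriented as $\{|\zeta|\geq1\}$. The tube is homotopy equivalent to a
circle, so we get a reference disc $D(c)$ for each such loop $c$, unique
up to homology. The {\bf flux} of $c$ is $\phi(c)=\int_{D(c)}\Omega$.
The flux of an end with state over $b$ is a function $a_\gamma(b)$, and
$da_\gamma=\pm\gamma$. The {\bf class} of a map $u$ with ends is
$e=[u]+\sum D(c_{\rm out})-\sum D(c_{\rm in})\in H_2$. Thus
\begin{equation}\label{stokes}
\per(e)=\sum\phi_{\rm out}-\sum\phi_{\rm in}+\int u^*\Omega .
\end{equation}
Changing the lift of an end by $\lambda\in\Lambda$ changes $e$ by
$\pm\langle\gamma,\lambda\rangle\ell$.

\begin{claim}\label{conserve}
If an infinitesimal deformation $\delta u$ of a holomorphic sphere with
ends preserves all fluxes, then $\Omega(\delta u,du)=0$. The punctures
are allowed to move.
\end{claim}

\begin{proof}
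This 1-form is unchanged by adding a tangent field to $\delta u$. So near
each end we may keep the puncture fixed. The form then has at most a
simple pole, with residue proportional to the variation of the flux.
Hence it is holomorphic on $\PP^1$.
\end{proof}

We describe deformations in two ways. For the first, take small closed
discs $V_i$ around the punctures, and let $S$ be the complement of smaller
discs. The graph of $u|_S$ has a Stein tubular neighbourhood
\cite[Chapter 3]{F1}. So holomorphic maps of $S$ close to $u$, with values
in $M_0$ or in a small deformation, are parametrized by a ball in the
Banach space of holomorphic maps $S\to\C^{2n}$. Here and below we use
$C^{1,1/2}$ norms. On $V_i$ the unknown is $(b,\beta)$. The difference of
the two maps on $S\cap V_i$, taken in the chart, is the {\bf mismatch}.
It is a holomorphic map of Banach spaces. Its derivative is the \v Cech
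differential of a symplectic vector bundle on $\PP^1$, so it is Fredholm
of index $2n$. The positions of the punctures can be added as parameters.

The second way is the observation of \cite{BDV}, applied over a curve.
Let $g\colon\PP^1\to\PP^n$ be non-constant and holomorphic, and let
$\sigma$ be a smooth lift of $g$ to $M^\circ$, possibly with ends. Then
$\bar\partial\sigma$ is a $(0,1)$-form with values in $g^*T^*\PP^n$, and
translation by a smooth section $\alpha$ adds $\bar\partial\alpha$ to it.
We obtain a class
\[
E(\sigma)\in H^1(g^*T^*\PP^n)=H^0(g^*T\PP^n\otimes K_{\PP^1})^*.
\]
It vanishes if and only if $\sigma$ has a holomorphic translate, which is
then unique. Up to a constant factor,
$E(\sigma)(dg)=\int\sigma^*\Omega$. If $\sigma$ is holomorphic near $0$,
the class lifts to $H^1(g^*T^*\PP^n(-j\cdot0))$, and this lift records the
$(j-1)$-jet of the translate at $0$. A \v Cech representative shows that
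$E$ extends holomorphically to nearby maps $g$. Since
$H^1(g^*T\PP^n)=0$, the equation $E=0$ is a finite-dimensional reduction
of the mismatch equation.

Let $\Lambda/\Lambda'$ be the group of monodromy coinvariants. It is
finite, because $b_1(M_0)=0$. Fix $m\geq5$ with $m\Lambda\subset\Lambda'$.
To {\bf twist} a lift by $\lambda\in\Lambda$ along an arc is to let it run
once around the loop $\lambda$ while crossing the arc.

\begin{claim}\label{top}
Let $g$ parametrize a general line, or a conic close to a union of two
general lines meeting outside $\Delta$.
\begin{enumerate}
\item[(a)] There is $o\in\Lambda/\Lambda'$ such that any collection of
ends with $\sum\gamma_{\rm out}-\sum\gamma_{\rm in}\equiv o$ is realized
by a smooth lift of $g$. A cyclic cover of degree $m$ of a general line
$L$, branched outside $\Delta$, has a smooth lift without ends through
any given point of $M^\circ$ over $L$.
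\item[(b)] Twisting along a 1-cycle $c$ with coefficients in $\Lambda$
changes the class of a lift by an element $[c]\in\ell^\perp/\ell$. These
elements span $\ell^\perp/\ell$ over $\Q$.
\item[(c)] Given $\gamma$ and a closed ball $B$, there is a bounded set
$\Theta\subset T^*B$ with the following property. For each
$\beta\in T^*B$ and $D\in\langle\gamma,\Lambda\rangle$ there are
$\lambda\in\Lambda$ and $t\in\R$ with $\langle\gamma,\lambda\rangle=D$
and $\beta+\lambda+t\gamma/2\pi i\in\Theta$. If $\beta$ is bounded and
$|D|$ is large, then $|t|\asymp|D|$, and the sign of $D$ determines that
of $t$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Choose local lifts near $g^{-1}(\Delta)$ and near the given point.
They extend to the complement of one point, around which the lift winds
by some element of $\Lambda$. Twisting along arcs moves and splits
windings, and changes them by any element of $\Lambda'$. On the cyclic
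cover the total winding is multiplied by $m$, and the monodromy group is
the same.

(b) Suppose that $\alpha\in\ell^\perp$ is orthogonal to all $[c]$. The
group $H^1(\PP^n\setminus\Delta,R^1\pi_*\Q)$ injects into its analogue for
a general line. Hence $\alpha=\pi^*\alpha'$ over $\PP^n\setminus\Delta$.
Multiplying by the $n$-th power of an ample class and pushing forward
shows that $\alpha'$ comes from $\PP^n$. So $\alpha$ is a combination of
$\ell$ and of the components of $\pi^{-1}(\Delta)$. By Proposition
\ref{M0}, $\alpha\in\Q\ell$.

(c) Since $\langle\gamma,i\gamma\rangle\ne0$, the subgroup
$(\Lambda\cap\gamma^\perp)+\R i\gamma$ is cocompact in $T^*_bB$. The
estimate for $t$ follows by pairing with $\gamma$.
\end{proof}

\subsection{Links and caps}

A {\bf link} is a holomorphic map $\C^*\to M_0$ with one input and one
output, at which the map (mismatch, input state) is a submersion.
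A {\bf cap} is a holomorphic map $\PP^1\setminus0\to M_0$ with one input,
at which the derivative of this map has corank one. This corank is forced
by \eqref{stokes}. We write $cB$ for the ball concentric with $B$ and $c$
times as large.

\begin{proposition}\label{links}
There are a conic $g_0$ as in Claim \ref{top}, disjoint closed balls
$B_j$, $j\in\Z/m$, centered on it with $2B_j\cap\Delta=\emptyset$, and
non-empty open cones $\mathcal C_j=-\mathcal C_j$ in $\Lambda_\R|_{B_j}$,
with the following property. Let $\sigma$ be a smooth lift of $g_0$ with
input $\gamma\in\mathcal C_j$ and output $\gamma'\in\mathcal C_{j+1}$.
Let $X\subset T^*B_j$ be compact, and $\delta>0$. For all large $k$, and
then all large $D\in\langle\gamma,\Lambda\rangle$ of a suitable sign,
there is a class $e=e(\sigma,k,D)$ such that:
\begin{enumerate}
\item[(a)] every $x\in X$ with
$a_\gamma(x)+\per(e)\in a_{\gamma'}(\frac12B_{j+1})$ is the input state
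of a link of class $e$, whose output state lies over $\frac34B_{j+1}$,
and whose input satisfies $\|(b,\beta)-x\|<\delta/2$ on $|\zeta|\leq2$;
\item[(b)] $\per(e)$ is the period of the class of $\sigma$, and
$(e,\ell)>0$. Twisting $\sigma$ along $c$ adds $[c]$ to $e$ modulo $\ell$.
Changing $D$ adds a nonzero multiple of $\ell$.
\end{enumerate}
The same holds for caps, if $\sigma$ has no output and the condition in
(a) is replaced by $a_\gamma(x)+\per(e)=0$.
\end{proposition}

\begin{proof}
{\bf Step 1: a family of conics.} Replace $\psi$ by a power. By Theorem
\ref{known}(b), near some point $b_*$ it is the translation by a closed
1-form $s$ with a non-degenerate zero at $b_*$. For small
$\nu\in\Lambda_\R$, the form $s-\nu$ has a zero $b_\nu$ with
non-degenerate symmetric derivative $H$. The points $b_\nu$ fill a
neighbourhood of $b_*$. In affine coordinates, consider the conics
\[
g(z)=b_\nu+\epsilon\,(c+zv+z^{-1}w).
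\]
Up to reparametrization, they form an open set of conics. Let $E_\nu(g)$
be the class of the cocycle $(s-\nu)\circ g$ on $|z|=1$. The space
$H^0(g^*T\PP^n\otimes K_{\PP^1})$ is spanned by $dg$, $v\,dz$ and
$\xi\,dz/z$ with $\xi\in\C^n$. We have $E_\nu(g)(dg)=0$, because $s-\nu$
is closed. The other $n+1$ components are proportional to
\[
Hc+O(\epsilon),\qquad H(v,w)+O(\epsilon).
\]
For small $\epsilon$ they vanish transversally. On their zero set the
cocycle splits, and the section on $|z|\geq1$ is the negative part of its
Laurent series. At the point $z=t/\epsilon$, with $t$ fixed, the conic and
this section are
\[
b_\nu+tv+O(\epsilon^2),\qquad \epsilon^2\big(Hw/t+O(\epsilon)\big).
\]
So evaluation in $T^*\PP^n$ has rank $2n-1$ on the zero set. By the proof
of Claim \ref{conserve}, the image of its derivative is the symplectic
orthogonal of the curve. If $\gamma(g')\ne0$, this hyperplane does not
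contain the vertical vector $\gamma$. Evaluation is then a submersion
modulo $\C\gamma$.

Since $n\geq2$, we can choose independent $v,w$ with $H(v,w)=0$ such that
both lines through $b_*$ in these directions are general. Fix a small
$\epsilon$, a corresponding conic $g_0$ with $E_0(g_0)=0$, and $m$
distinct points $z=t_j/\epsilon$ on it outside $\Delta$. When $\nu$ varies
as well, evaluation at two of them is a real submersion to
$\PP^n\times\PP^n$, since this is so for the limiting lines. Take small
balls $B_j$ around these points. Any $b\in B_j$ and $b'\in B_{j+1}$ are
then joined by a zero of some $E_\nu$, in a compact family close to $g_0$.
Let $\mathcal C_j$ consist of those $\gamma$ which are nonzero on the
tangents to these conics over $B_j$.

{\bf Step 2: a large multiple.} Let $\lambda\in\Lambda$, with
$\nu=\lambda/k$ small. Replace $\sigma$ by $\psi^k\sigma$ on $|z|<1$, and
interpolate near $|z|=1$ by a cutoff multiple of $ks-\lambda$. The
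obstruction of the new lift is $E(\sigma)\pm kE_\nu$. Its class depends on
$\lambda$ only through a term $\pm\langle\lambda_1,\lambda\rangle\ell$,
where $\lambda_1$ is the winding of $\sigma$ along $|z|=1$. We keep
$\lambda$ in a sublattice of finite index on which
$\langle\lambda_1,\cdot\rangle$ takes values in
$\langle\gamma,\Lambda\rangle$.

Put the ends at $\zeta=0,\infty$. Given $x=(b,\beta)$, choose
$b'\in\frac12B_{j+1}$ with $a_{\gamma'}(b')=a_\gamma(b)+\per[\sigma]$.
Take the conic joining $b$ and $b'$, and approximate its parameter $\nu$
by $\lambda/k$ within $O(1/k)$. We impose the following equations on $g$:
\begin{itemize}
\item $g(0)=b$ and $a_{\gamma'}(g(\infty))=a_{\gamma'}(b')$; by
\eqref{stokes}, the obstruction then vanishes on $dg$;
\item the other $n+1$ components of the obstruction vanish;
\item the input state of the holomorphic translate is $\beta+\lambda'$
modulo $\C\gamma$, where $\lambda'\in\Lambda$.
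\end{itemize}
Divide the last two groups by $k$. The left-hand sides are then
$O(1/k)$-close to a map which is a submersion. This follows from Step 1,
since reparametrizations fixing $0$ move $g(\infty)$. By Claim
\ref{top}(c), we can choose $\lambda'$ so that the chosen conic solves
these equations within $O(1/k)$, and we can prescribe
$\langle\gamma,\lambda'\rangle$ as we like. For large $k$ the implicit
function theorem gives an exact solution, uniformly in $x$.

Change the lift of the input by $\lambda'$, and rescale $\zeta$ to make
the state equal to $x$. Rescaling supplies the missing direction
$\C\gamma$, so we have a link. Prescribe $\langle\gamma,\lambda'\rangle$
so that $\lambda$ and $\lambda'$ together contribute $D\ell$ to the class.
The class is then independent of $x$. For large $D$ of the right sign,
the rescaling moves $|\zeta|\leq2$ deep into the end, and
$\|(b,\beta)-x\|$ is exponentially small in $|D|$. This proves (a).
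Part (b) follows from the construction and from $E_\nu(dg)=0$. For caps,
omit the equation at $\infty$.
\end{proof}

We say that a class $e$ is {\bf available} at $x$ if the condition in (a)
holds. We now fix a system of residues
$\gamma_j=N\gamma_j^0+\delta_j$, with
$\gamma_j^0\in\mathcal C_j\cap m\Lambda$, $\delta_j\equiv jo$, and $N$
large. Here $o$ belongs to $g_0$. There are links from $\gamma_j$ to
$\gamma_{j+1}$, and caps for $\gamma_{m-1}$.

Every complex number lies within a fixed distance $C_0$ of some
$\per[c]$. By twisting, choose one {\bf basic} link class for each $j$ and
one cap class, all with $|\per|\leq C_0$. Choose the reference discs so
that $|a_{\gamma_j}|\leq C_0$ at the center of $B_j$. At one position
$j$, add the classes obtained by a second value of $D$, and by twisting
with large positive and negative multiples of cycles which span
$\ell^\perp/\ell$. A {\bf round} is a sequence of $m$ link classes from
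$\gamma_{m-1}$ back to $\gamma_{m-1}$. We obtain:
\begin{equation}\label{rounds}
\parbox{0.82\linewidth}{the classes $e_1,\dots,e_r$ of the rounds span
$H_2\otimes\Q$, satisfy $(e_i,\ell)>0$, and the convex hull of their
periods contains the disc of radius $2$.}
\end{equation}

All these periods are bounded independently of $N$. Starting from a
bounded flux, we can add rounds indefinitely and keep the flux bounded:
when it is large, some round decreases it. Also, by the Steinitz
rearrangement lemma, any finite collection of rounds with bounded total
period can be ordered so that all partial sums are bounded. These bounds
do not depend on $N$, while $a_{\gamma_j}(\frac12B_j)$ contains a disc
around $0$ whose radius tends to infinity with $N$. We fix $N$ so large
that every link is available, with room to spare, in both procedures,
provided that the flux at $\gamma_1$ is initially at most $C_0+2$.

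\subsection{Teeth}

Choose a linear Darboux basis of $T^*\C^n$ and a small ball $B'$ inside
$\frac12B_0$. We require that the projections of the basis vectors be
directions of general lines through every point of $B'$. For each basis
vector we label the coordinates $(a,\theta,y)$ so that this vector is
$\partial_\theta$ and $\Omega=da\wedge d\theta+\omega$.

\begin{definition}
A {\bf tooth} at $x^*\in T^*B'$ is a holomorphic sphere $u$ whose ends are
outputs over $\frac12B_0$, with residues in $\mathcal C_0\cap m\Lambda$,
such that $u(\zeta)=x^*+\zeta\partial_\theta+O(\zeta^3)$ at a marked point
$\zeta=0$, and:
\begin{enumerate}
\item[(T1)] an infinitesimal deformation which preserves $u(0)$ and all
fluxes is a reparametrization;
\item[(T2)] if the fluxes may vary, infinitesimal deformations realize
every variation of the 2-jet at $0$.
\end{enumerate}
\end{definition}

Suppose that $u$ has $k$ ends. Normalize its deformations by requiring
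the $\theta$-coordinate to be $\theta+\zeta+O(\zeta^3)$. They are then
parametrized by the coordinates $(\theta,y)$ of $u(0)$ and the fluxes
$\phi_1,\dots,\phi_{k-1}$. Indeed, with moving punctures the mismatch has
index $2n+k$, and we have imposed $2n+k$ conditions. The linearized system
is injective by \eqref{stokes}, Claim \ref{conserve} and (T1).

For fixed fluxes, these curves sweep out a hypersurface $a=a(\theta,y)$.
By Claim \ref{conserve} they are its characteristics. The condition on
the 2-jet says that $da$ and $\partial_\theta\,da$ vanish at $x^*$.
Writing $d=|(\theta,y)-(\theta^*,y^*)|$, we get
\begin{equation}\label{jets}
a=a^*+O(d^2),\qquad u'(0)=\partial_\theta+A(y-y^*)+O(d^2),\qquad
u''(0)=O(d).
\end{equation}
We call $A\in\mathfrak{sp}(2n-2,\C)$ the {\bf curvature} of the tooth.

\begin{proposition}\label{teeth}
There is a tooth at every $x^*\in T^*B'$, for every basis vector.
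Moreover, there are teeth at $x^*$ with curvatures $A^0,\dots,A^l$ such
that the quadratic forms $\omega((A^i-A^0)y,y)$ have no common zero
$y\ne0$.
\end{proposition}

\begin{proof}
Start from a cover $g$ of degree $m$ of the line in the given direction,
and a smooth lift without ends which is holomorphic near $0$ and has the
required 2-jet. Perturb $g$, keeping this jet. We may assume that $g$ is
an immersion, and that the linear forms $\gamma\mapsto\gamma(g'(z))$ on
$\Lambda_\C$ are not all proportional, as $z$ runs over a small disc
$Z\not\ni0$ mapped into $\frac12B_0$.

A {\bf dipole} is a pair of ends at $z,z'\in Z$ with residues
$\pm\gamma\in\mathcal C_0\cap m\Lambda$, where $\gamma(g')\ne0$ at both
points. We use the obstruction in $H^1(g^*T^*\PP^n(-3\cdot0))$. Up to a
constant factor, a dipole adds to it the functional
$\xi\mapsto\int_z^{z'}\gamma(\xi)$. If $g$ varies and the fluxes are
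fixed, the ends move by $\delta z=-\gamma(\delta g)/\gamma(g')$. So the
derivative of this functional is the sum of a term linear in $\gamma$
and of
\begin{equation}\label{bdry}
\frac{\gamma(\delta g)\gamma(\xi)}{\gamma(g')}(z)-
\frac{\gamma(\delta g)\gamma(\xi)}{\gamma(g')}(z').
\end{equation}

Let $W$ be the linear span of the pairs (value, derivative) of all
dipoles. The values span the whole obstruction space. Moreover, $W$
contains
\begin{equation}\label{rankone}
\big(0,\ \gamma(\delta g(z))\gamma(\xi(z))\big)
\quad\text{for }z\in Z\text{ and }\gamma\text{ conormal to }g
\text{ at }z.
\end{equation}
To see this, apply a linear form vanishing on $W$ to a dipole with
general $z,z'$. We get a rational function of $\gamma$ which vanishes on
a Zariski dense subset of $\Lambda_\C$. By \eqref{bdry}, its polar part
along $\gamma(g'(z))=0$ is the value of the form on \eqref{rankone}.

Every element of $W$ is a finite sum of dipoles. Indeed, the dipoles with
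given $\gamma$ form a connected family through $0$. So some finite sum of
these families maps submersively to $W$ at some point, and the set of
dipoles is closed under negation. Include three such submersive groups in
the sum. Any two ends can then be moved freely without changing the sum,
so all ends can be made distinct.

Choose dipoles which make the obstruction vanish. Property (T2) holds,
because the ends vary its value submersively and $g^*T\PP^n$ is a quotient
of $\mathcal O(m)^{n+1}$. The deformations in (T1) form the kernel of the
derivative of the obstruction, viewed as a bilinear form on
\[
H^0(g^*T\PP^n(-0))\times H^0(g^*T\PP^n\otimes K_{\PP^1}(0)).
\]
Both spaces are isomorphic to $H^0(g^*T\PP^n(-1))$. A suitable sum of the
forms \eqref{rankone} has as its kernel only the two-dimensional space of
tangent fields. Adding a general multiple of this sum gives (T1).

Now fix $y\ne0$, and let $\delta u$ be the deformation with fixed fluxes
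and $\delta u(0)=(0,0,y)$. Its projection $\delta g$ is not tangent to
$g$, since otherwise $\delta u$ would be a reparametrization. Choose
$z,\gamma$ in \eqref{rankone} with $\gamma(\delta g(z))\ne0$, and add $t$
times this element, with $t\ne0$ small. The new tooth has a curvature
$A^t$, determined by the derivative of the obstruction. So $A^t$ can be
computed on the old tooth, by allowing a simple pole at $z$ with vertical
residue proportional to $t\gamma(\delta g(z))\gamma$. Let $\delta u^t$ be
the resulting field with the same value at $0$. The function
$\Omega(\delta u^t,\delta u)$ is holomorphic at the ends, where the polar
terms cancel by the formula for $\delta z$. It has a simple pole at $z$
and no other. So it has degree one, and its derivative at $0$, which is
$\omega((A^t-A^0)y,y)$, is nonzero. Finitely many such teeth suffice for
all $y$.
\end{proof}

\subsection{Curves with boundary in a chart}

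Let $U\to X$ be a local biholomorphism. A {\bf $U$-curve} is a holomorphic
map to $X$, defined near a smoothly bounded compact connected domain
$S\subsetneq\PP^1$, which lifts to $U$ near $\partial S$. Let
$\Sigma\subset X$ be the set of images of interior points of $U$-curves.

\begin{lemma}\label{RH}
Let $K\subsetneq\PP^1$ be compact with smooth boundary. Let
$f\colon\PP^1\to X$ be continuous and holomorphic near $K$, and suppose
that it maps the closure of $\PP^1\setminus K$ into $\Sigma$. Then $f|_K$
is a uniform limit of $U$-curves whose domains contain $K$, and which
agree with $f$ at a given point of $K$.
\end{lemma}

\begin{proof}
This is the standard Riemann--Hilbert construction. By deforming a
$U$-curve, we find around each point of $\Sigma$ an open set $W$ and a
holomorphic family of $U$-curves $s\colon W\times S'\to X$ with
$s(x,0)=x$. Here $S'$ lies in the open unit disc. Add to $K$ a fine graph,
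so that the union is connected and $f$ maps the closure of each
complementary disc into one of the sets $W$. By Mergelyan's theorem
\cite{F2}, we may assume that $f$ is holomorphic near a thickening of
this union.

Let $1\leq|z|\leq2$ be a collar of a boundary circle $|z|=2$. On the part
of the collar where $(z/2)^k\in S'$, use the map $s(u_2(z),(z/2)^k)$, with
$u_2$ close to $f$. On $1\leq|z|\leq3/2$ it has to agree with a
perturbation $u_1$ of $f$ on the rest of the domain. As $k\to\infty$, this
equation tends to $u_1=u_2$, whose linearization is a Cousin problem on an
open Riemann surface. It is surjective, also with one value prescribed,
and the implicit function theorem applies.
\end{proof}

\begin{proposition}\label{U}
There is a convex open set $U\Subset T^*B'$ such that every point of $M_0$
lies on a $U$-curve.
\end{proposition}

\begin{proof}
First let $U=T^*B'$. Given $x\in M^\circ$, take a general line through
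$\pi(x)$ meeting $B'$, and a smooth lift through $x$ as in Claim
\ref{top}(a). Remove a small disc lying over $B'$. On the rest we can
solve the $\bar\partial$-equation, keeping the value $x$. The boundary of
this translate is contractible over $B'$, so it lifts to $U$. Thus
$M^\circ\subset\Sigma$. Any point of $M_0$ is the center of a small disc
with boundary in the simply connected set $M^\circ$. Lemma \ref{RH} gives
$\Sigma=M_0$. Finitely many families of $U$-curves cover $M_0$, so $U$ can
be made relatively compact.
\end{proof}

\section{Closing the ends on a small deformation}\label{chains}

Fix convex open sets $U\Subset U'\Subset T^*B'$, with $U$ as in
Proposition \ref{U}. By (T2), a tooth deforms to teeth at all nearby
points. For each basis vector, cover $\overline U$ by finitely many such
{\bf families of teeth}, in each of which the fluxes vary by less than
$1$. Add the families of the teeth with curvatures $A^0,\dots,A^l$ at one
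point $x_*\in U$. For every end of every family, choose an {\bf entry}
link class leading to $\gamma_1$, after which the flux is at most $C_0+1$.
An end will be continued by its entry link, then by basic links up to
$\gamma_{m-1}$, then by some rounds, and finally by the cap. In
Proposition \ref{links} we always take for $X$ the closed
1-neighbourhood of the set $\Theta$ of Claim \ref{top}(c), and we take
$\delta$ small compared with the balls $B_j$.

Let $(M_t,\Omega_t)$ be a small deformation of $(M_0,\Omega)$. The chart
$T^*B'$ and the tubes are Stein and have $H^2=0$. By Stein neighbourhoods
and Moser's argument, their maps to $M_0$ deform, on any relatively
compact part, to symplectic local biholomorphisms to $M_t$. So fluxes and
classes make sense on $M_t$, and \eqref{stokes} holds. For a loop in $U'$
the reference disc is taken in $U'$. Proposition \ref{U} persists on
$M_t$.

\subsection{Pieces}

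Write a loop \eqref{loop} on $|\zeta|=1$ as $(b,\beta)=x+q$, where $q$ is
the part with positive Fourier modes. Let $R$ be large. Call $x$
{\bf admissible} if its constant term lies in $X$ and the remainder has
norm at most $1/R$.

For a tooth, we cut out a fixed small disc $|\zeta|<\epsilon_0$, and write
the boundary loop in $U'$ as $p+(a,\theta,y)+q$. Here $p$ has negative
modes and $q$ has positive modes, normalized as before. In this case we
put $x=(p,\theta,y,\phi_1,\dots,\phi_{k-1})$. Adding $p$ as a parameter to
the mismatch equation on $M_0$ defines a holomorphic map $Q_0(x)=(a,q)$
on a fixed neighbourhood of the family.

\begin{proposition}\label{pieces}
Let $R$ be large, and then let $M_t$ be close enough to $M_0$. Let $x_0$
be admissible, and let one of the chosen link classes be available at its
constant term. For $\|x-x_0\|\leq R^{-2}$ and $\|q'\|\leq\delta$ there is
a holomorphic annulus in $M_t$, depending holomorphically on $(x,q')$,
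with input loop $x+q$ and output loop $x'+q'$, such that:
\begin{enumerate}
\item[(a)] $x'$ is admissible and $\|q\|<\delta$;
\item[(b)] $(x',q)$ is $R^2$-Lipschitz in $x$ and $e^{-R/2}$-Lipschitz
in $q'$;
\item[(c)] its class is the link class plus a multiple of $\ell$ which
does not depend on $x_0$.
\end{enumerate}
The same holds for teeth, with several outputs and no bound on $q$; their
$(a,q)$ differs from $Q_0(x)$ by at most $e^{-R/2}$. It also holds for
caps, if $a_\gamma(x_0)+\per(e)$ is small. A cap may have a mismatch along
one circle, and this vanishes when the input flux is $-\per(e)$.
\end{proposition}

\begin{proof}
Work first on $M_0$. By compactness, finitely many local families of
links suffice. The negative modes of $x$ are a small parameter in the
mismatch equation.

At an output, cut the end along $|\zeta|=e^T$, rescale this circle to
the unit circle, and change the lift by $\lambda\in\Lambda$. By Claim
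\ref{top}(c), we can bring the state into $\Theta$ with $R\leq T\leq CR$
and with $\langle\gamma',\lambda\rangle$ depending only on $R$ and the
tube. This gives (c). The effect on $(b,\beta)$ is to add to $\beta$ a
holomorphic form $\kappa(b)$ of size $O(R)$.

Look for $(b,\beta)$ on the end as $G+J$, where $G$ is holomorphic at
$\infty$ and $J$ has positive modes. The output loop has positive part
$q'$ exactly when, on the cutting circle,
\[
J^b=q'^b,\qquad J^\beta=q'^\beta-[\kappa(G^b+q'^b)]_{>0}.
\]
Thus $J=O(R)$ on this circle, and $J=O(Re^{-R})$ where the mismatch is
measured. The implicit function theorem solves the mismatch equation, and
the solution is within $O(Re^{-R})$ of the one with $J=0$. On the cutting
circle $G=G(\infty)+O(e^{-R})$, and therefore
\[
x'=G(\infty)+\big(0,\kappa(G^b(\infty))\big)+O(Re^{-R}).
\]
These estimates hold for $\|q'\|\leq2\delta$ and for $x$ in a ball
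independent of $R$. The Cauchy estimates give (a) and (b).

For a cap, solve the equation mismatch $=\tau\chi$ instead. Here
$\tau\in\C$ is a new unknown, and $\chi$ is a fixed cocycle with
$\oint\Omega(\chi,du)\ne0$. This removes the cokernel. By Stokes' formula,
$\phi_{\rm in}+\per(e)$ equals $\tau$ times a nonzero factor.

Finally, fix $R$. Only bounded parts of the tubes have been used. Passing
to $M_t$ changes all the equations, including the triangular one for $J$,
by uniformly small holomorphic terms.
\end{proof}

From now on the classes of links, rounds and teeth include the multiples
of $\ell$ from (c). Property \eqref{rounds} still holds.

\subsection{Chains}

We attach pieces to the ends of a tooth one at a time, matching the
loops. The choice of each piece depends on the current solution.
A {\bf tooth of depth $j$} is the result of $j-1$ such steps, each applied
to all ends which are not yet capped. Setting $q'=0$ at the remaining
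outputs gives a holomorphic map $Q_j(x)=(a,q)$. Put $\rho_j=(2R^2)^{-j}$.

\begin{proposition}\label{tower}
The map $Q_j$, $j\geq1$, is defined on a ball of radius $\rho_j$. Given
$x_0$ in the concentric ball of half the radius, we can attach pieces of
any classes available at the outputs for $x_0$. The resulting $Q_{j+1}$
is defined on the ball of radius $\rho_{j+1}$ around $x_0$, where
\begin{equation}\label{close}
\|Q_{j+1}-Q_j\|\leq\rho_{j+1}^{100}.
\end{equation}
\end{proposition}

\begin{proof}
Put $L=R^2$ and $\epsilon=e^{-R/2}$, and use maximum norms over the ends.
We prove by induction that the tooth of depth $j$ is defined for
$\|q'\|\leq\delta$, that its output $x'$ is $(2L)^j$-Lipschitz in $x$ and
$2\epsilon$-Lipschitz in $q'$, and that $(a,q)$ is
$(2\epsilon)^j$-Lipschitz in $q'$.

Center the new pieces at $x'(x_0,0)$. For $\|x-x_0\|\leq\rho_{j+1}$, the
point $x'(x,q')$ is within $1/2L+2\epsilon\delta<1/L$ of this center. If
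$q''$ is the positive part at the new outputs, the matching condition is
$q'=q_{\rm new}(x'(x,q'),q'')$. This is a contraction with constant
$2\epsilon L$. Its solution is $2L(2L)^j$-Lipschitz in $x$ and
$2\epsilon$-Lipschitz in $q''$. Substitution gives the three estimates
for $j+1$. It also gives $\|Q_{j+1}-Q_j\|\leq(2\epsilon)^j\delta$, which
implies \eqref{close} for large $R$.
\end{proof}

Estimate \eqref{close} also holds for $j=0$. By the Cauchy estimates, on
its half-ball every $Q_j$ is $C^3$-close to $Q_0$, uniformly in $j$, with
an error tending to $0$ as $R\to\infty$. Suppose that $p=0$ and that no
cap has been attached. The outputs with $q'=0$ then extend to ends in the
abstract tubes, and the proof of Claim \ref{conserve} applies. So
\eqref{jets} holds for $Q_j$, with uniform constants, near any point at
which the 2-jet is $x^*+\zeta\partial_\theta$.

\begin{lemma}\label{refine}
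Consider a holomorphic equation $\mathcal S(X,Q(X))=0$ in Banach spaces.
Here $Q$ is a finite collection of teeth of depth $j\geq0$, evaluated at
components of $X$, with the maximum norm. Suppose that it has a solution
lying in the half-balls. Let $C\leq\rho_{j+1}^{-10}$ bound the norm of a
right inverse of the linearization, and also the first two derivatives of
$\mathcal S$ on a ball of radius $1/C$ around the solution. Then we can
increase the depth any finite number of times, each time with any classes
available at the current solution. There remains a solution within
$\rho_{j+1}^{50}$ of the original one.
\end{lemma}

\begin{proof}
Center the new pieces at the current solution, and write $\rho$ for the
new radius. By \eqref{close}, the equation changes by $O(\rho^{90})$ on a
ball of radius comparable to $\min(\rho,1/C)$. Newton's method gives a new
solution at distance $O(\rho^{80})$, where the linearization differs from
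the previous one by $O(\rho^{60})$. These changes form geometric series,
so the hypotheses persist with $2C$ in place of $C$.
\end{proof}

We fix $R$ so large that the lemma applies with $j=0$ to the equations
which prescribe the 2-jet of a tooth; they are submersive by (T2). We also
require that the curvatures of the teeth of any depth in the $l+1$ special
families, near $x_*$, stay in small closed balls around $A^0,\dots,A^l$.
These balls are chosen so that the conclusion of Proposition \ref{teeth}
holds for any matrices in them.

\section{Ergodicity and periods}\label{ratner}

Now let $M$ be projective with dense periods, and let $\eta$ be an ample
class. We scale the form $\Omega_0$ of $M_0$ and the form $\Omega$ of $M$
to have the same norm. By \eqref{rounds}, there is a real class
$w=\sum w_ie_i$ with all $w_i>0$ and with zero period on $M_0$. It
satisfies $(w,\ell)>0$.

\begin{proposition}\label{charts}
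There are finitely many isomorphisms of $(M,\Omega)$ with deformations
$(M_t,\Omega_t)$, as close to $M_0$ as we wish, and a decomposition
$\eta=w^1+\dots+w^s$ with the following property. The class $w^j$ has zero
period, and is a combination with strictly positive coefficients of the
classes of all rounds, transported by the $j$-th isomorphism.
\end{proposition}

\begin{proof}
Let $P$ be the period plane of $M$, let $G=SO^+(H^2(M,\R))$, and let
$\Gamma\subset G$ be the monodromy lattice. For an isotropic
$\xi\in P^\perp$ and a negative $\xi'\in P^\perp\cap\xi^\perp$, put
$u_t=\exp(t\,\xi\wedge\xi')$. Any non-empty open set of such generators
spans $\mathfrak h=\mathfrak{so}(P^\perp)$. So for a very general
generator, each rational subalgebra containing it contains $\mathfrak h$.
We have
$\mathfrak g=\mathfrak h\oplus(P\otimes P^\perp)\oplus\Lambda^2P$. Hence a
proper subalgebra containing $\mathfrak h$ is $\mathfrak h$,
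$\mathfrak h\oplus\Lambda^2P$, or the stabilizer of a vector in $P$. None
of these is rational, because $P$ has no nonzero rational vectors. By
Ratner's theorem and the rationality of orbit closures \cite{Ra,Sh}, the
set $\{\Gamma u_t: t\geq t_0\}$ is dense in $\Gamma\backslash G$ for every
$t_0$.

Take $\xi$ whose projection to $\operatorname{NS}(M)_\R$ is ample. By
\cite{Bo}, all classes of the positive cone close to $\xi$ are K\"ahler.
Choose $g\in G$ with $g\Omega=\Omega_0$ and $g\xi=\ell$. There are
$\gamma_k\in\Gamma$ and $t_k\to\infty$ such that
$g_k=\gamma_ku_{t_k}\to g$. Let $M_k$ be the small deformation of $M_0$
with period $\gamma_k\Omega=g_k\Omega$.

Let $v$ be a real $(1,1)$-class on $M_0$ with $(v,\ell)>0$. The class
$v_k=g_kg^{-1}v$ has type $(1,1)$ on $M_k$ and tends to $v$. The ray of
$\gamma_k^{-1}v_k=u_{t_k}g^{-1}v$ tends to the ray of $\xi$. Applying this
to a K\"ahler class, we see from the Torelli theorem that $\gamma_k$ is
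induced by an isomorphism $M\cong M_k$ for large $k$. Applying it to $w$,
we get a positive combination of rounds with zero period and with ray
close to $\xi$.

Since $P$ is not rational, there is a real $(1,1)$-class $\tau$ orthogonal
to $\operatorname{NS}(M)$ such that $\eta\pm\tau$ are isotropic. Sums of
isotropic vectors close to these two fill a neighbourhood of $2\eta$ in
$P^\perp$. So $\eta$ is in the interior of the cone spanned by finitely
many very general $\xi$ as above. This remains true after a small
perturbation of these vectors.
\end{proof}

Fix these isomorphisms. Denote by $U_j\to M$ the chart $U$ given by the
$j$-th one. Fix $m'\geq1$ such that $m'H_2$ lies in the group generated by
the rounds, for each $j$.

\begin{lemma}\label{budget}
Let $I$ be a finite set, mapped onto $\{1,\dots,s\}$. Let $e\in m'H_2$,
and let $t_\alpha\in\C$, $\alpha\in I$, satisfy $\sum t_\alpha=-\per(e)$.
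There are sums of rounds $c_\alpha$, each for the isomorphism assigned to
$\alpha$, such that $\per(c_\alpha)$ is arbitrarily close to $t_\alpha$,
all multiplicities are arbitrarily large, and
$\sum\per(c_\alpha)=-\per(e)$.
\end{lemma}

\begin{proof}
The periods of $m'H_2$ are dense. Choose $c'_\alpha\in m'H_2$ with periods
close to $t_\alpha$ and with sum $-e$. Write $\eta=\sum w_\alpha$, where
$w_\alpha$ is a positive multiple of the corresponding $w^j$. By
Dirichlet's theorem, there are arbitrarily large integers $k$ such that
$k\eta\in m'H_2$ and each $kw_\alpha$ is very close to some
$c''_\alpha\in m'H_2$. Then $\sum c''_\alpha=k\eta$, which has zero
period. Put $c_\alpha=c'_\alpha+c''_\alpha$. Rounding down the
coefficients of $kw_\alpha$ gives a sum of rounds which differs from
$c_\alpha$ by a bounded element of the group they generate. So the
multiplicities in $c_\alpha$ can be taken to tend to infinity with $k$.
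\end{proof}

\section{Runge approximation}\label{runge}

We prove that (ii) implies (i) in Theorem \ref{main}.

\subsection{A sphere which is holomorphic up to shears}

\begin{definition}
A {\bf layer} of a smooth map $f\colon\PP^1\to M$ is a closed disc or
annulus $V\subset\C$ with a lift $f=(a,\theta,y)$ to some $U_j$, for one
of the labellings of the coordinates. We require that $a$ and $y$ be
holomorphic, that $a'\ne0$, and that
$\mu=\partial\theta/\partial\bar z$ have support in the interior of $V$.
The {\bf mass} of the layer is $\sup_z\int|\mu(w)|\,|z-w|^{-1}dA(w)$.
\end{definition}

\begin{proposition}\label{sphere}
Any holomorphic map defined near $K$ is approximated on $K$ by a smooth
map $f\colon\PP^1\to M$ with $[f]\in m'H_2$, which is a holomorphic
immersion outside finitely many disjoint layers. The layers are disjoint
from $K$ and have arbitrarily small mass. For each $j\leq s$ there is an
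{\bf extra} layer with $\mu=0$, mapped into $U_j$ near $x_*$.
\end{proposition}

\begin{proof}
Enlarge $K$ to have smooth boundary, and add $s$ small discs mapped into
the charts $U_j$ near $x_*$, with $a'\neq0$. Since $M$ is simply
connected, Lemma \ref{RH} and Proposition \ref{U} give an approximating
$U_1$-curve. After a perturbation it is an immersion. Filling its holes in
$U_1$ defines a homology class. Cut two tiny holes, very close to each
other, in the first added disc, and pass to the cyclic cover of degree
$m'$ branched inside them. This multiplies the class by $m'$. Away from
the two holes, the coordinate on one sheet is as close as we wish to a
M\"obius function of the old one. So we still have an approximation on
$K$.

Near the boundary of a hole the curve is a holomorphic map $F$ to the
convex set $U_1$. Let $F_1$ be a general affine map to $U_1$, defined on
the hole and on this collar. Pass from $F$ to $F_1$ in $2nk$ steps, going
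through the coordinates in turn, and changing one coordinate by the
corresponding component of $(F_1-F)/k$ at each step. Make the steps by
cutoff functions on successive annuli in the collar. The derivatives of
the intermediate coordinates have a bounded number of zeros. So each
annulus can have width at least $c/k$ and avoid the critical points of
the conjugate coordinate. It is then a layer of mass $O(k^{-1}\log k)$.
For general $F$ and $F_1$, the intermediate maps are immersions.
\end{proof}

We take the masses small compared with the inverse of the bound for the
curvatures of all teeth. In each layer choose a smoothly bounded compact
set $V'$ in the interior, with non-empty interior containing
$\operatorname{supp}\mu$. Let $S$ be the complement of small
neighbourhoods of these sets. We use the covering of $\PP^1$ by $S$ and
the layers, as in Subsection \ref{ends}.

\subsection{Grafting the teeth}

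Let $h\to0$. The symbol $\tO$ denotes a bound up to a power of $|\log h|$.

\medskip
{\bf Step 1: the sites.} The {\bf sites} $z^*_\nu$ are the points of the
lattice $h\Z[i]$ in the sets $V'$. In the first extra layer we use $l+1$
equally spaced translates of this lattice, one for each special family of
teeth. By adding a few nearby points, divide the sites of each lattice
into blocks of $m'$ consecutive points. Assign one family of teeth to each
block.

Choose the depth $j$ with $\rho_{j+1}\leq h^{1/2}<\rho_j$. By Lemma
\ref{refine}, for each site there is a tooth of depth $j$, without caps,
whose 2-jet is $f(z_\nu^*)+\zeta\partial_\theta$ for $p=0$ and suitable
fluxes. Its rounds are chosen to keep the fluxes bounded. Let $A_\nu$ be
its curvature. Pass to a subsequence of $h$ along which, on each lattice,
the step functions with values $A_\nu$ converge weakly to a bounded
function $A_i(z)$.

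\medskip
{\bf Step 2: the transversal bundle.} In the first extra layer take small
smooth functions $\mu_0,\dots,\mu_l$, supported in the interior of $V'$,
with sum zero. In the other layers put $\mu_0=\mu$. Define a holomorphic
symplectic bundle $\mathcal Y$ of rank $2n-2$ on $\PP^1$. On $S$ it is
$(f')^\perp/f'$. On a layer its sections are the solutions of
\begin{equation}\label{Y}
\partial Y/\partial\bar z=\sum\mu_iA_iY.
\end{equation}
The gluing is $\xi\mapsto Y=\xi^y-\xi^ay'/a'$.

Choose the $\mu_i$ so that $h^0(\mathcal Y(-1))$ is minimal. We claim that
it is zero. By Serre duality, $H^1(\mathcal Y(-1))$ is dual to
$H^0(\mathcal Y(-1))$. Add $t\chi$ to $\mu_i$ and subtract it from
$\mu_0$. The derivative in $t$ gives a map from the kernel to the
cokernel of the $\bar\partial$-operator, whose quadratic form is
$\int\chi\,\omega((A_i-A_0)Y,Y)$. By minimality it vanishes for all $\chi$
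and $i$. By Proposition \ref{teeth} and the choice of $R$, every section
$Y$ then vanishes on an open set, hence everywhere. As $\mathcal Y$ has
degree zero, it is trivial.

\medskip
{\bf Step 3: the fluxes.} At a site of the $i$-th lattice we want a pole
with residue close to $h^2\mu_i(z_\nu^*)/\pi$. A residue $r^*_\nu$
corresponds to the flux $\phi_\nu=-2\pi i\,r^*_\nu a'(z^*_\nu)$. Riemann
sums of smooth compactly supported functions converge faster than any
power of $h$, and $\per[f]=-2i\sum_V\int a'\mu\,dA$. So we can choose
$r^*_\nu\neq0$ within $h^6/2$ of the wanted values, with
\begin{equation}\label{total}
\sum\phi_\nu=\per[f].
\end{equation}

The first $k-1$ ends of each tooth have the fluxes found in Step 1. The
flux of the last end is determined by $\phi_\nu$ and \eqref{stokes}. Let
$e$ be the sum of $[f]$, of the classes of all teeth, and of the entry,
initial basic and cap classes of all their ends. Because of the blocks,
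$e\in m'H_2$. Apply Lemma \ref{budget} to the set of all ends; the extra
layers ensure that every isomorphism occurs. After an arbitrarily small
change of the fluxes which preserves \eqref{total}, we get the following.
\begin{equation}\label{plan}
\parbox{0.82\linewidth}{For each end there is a finite list of classes,
containing those already attached and finishing with the cap, whose total
period is minus the flux of the end.}
\end{equation}
We redefine $r_\nu^*$ from the new $\phi_\nu$, and keep all fluxes fixed.

\medskip
{\bf Step 4: the equations in a layer.} On $V$ write
\[
f=f_0+\frac1\pi\int\frac{\mu(w)\,dA(w)}{z-w}\,\partial_\theta,
\]
with $f_0$ holomorphic. The unknowns are a holomorphic map
$G\colon V\to\C^{2n}$ and, for each site, $z_\nu$,
$\log(r_\nu/r^*_\nu)$, $\theta_\nu$, $y_\nu$ and $p_\nu$. The tooth
returns $(a_\nu,q_\nu)$. Put
\[
F(z)=f_0(z)+G(z)+\sum_\nu q_\nu\Big(\frac{r_\nu}{z-z_\nu}\Big),
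\]
and let $F_\nu$ be the same expression without the $\nu$-th term. The map
$F$ is defined outside the holes $|z-z_\nu|<|r_\nu|/\epsilon_0$. It
matches the teeth and has the prescribed fluxes if
\begin{gather}
p_\nu(\zeta)=F_\nu(z_\nu+r_\nu/\zeta)-F_\nu(z_\nu),\label{e1}\\
F_\nu(z_\nu)=(a_\nu,\theta_\nu,y_\nu),\label{e2}\\
\frac1{r_\nu^*}\sum_{k\geq1}\frac{r_\nu^k}{(k-1)!}\,
\Omega\big(F_\nu^{(k)}(z_\nu),q_{\nu,k}\big)=a'(z_\nu^*).\label{e3}
\end{gather}
Here $q_{\nu,k}$ are the Taylor coefficients of $q_\nu$.

The {\bf model system} consists of \eqref{e2} and \eqref{e3}, with the
tooth replaced by
\[
a_\nu=a(z_\nu^*),\qquad
q_\nu(\zeta)=\big(\partial_\theta+A_\nu(y_\nu-y(z^*_\nu))\big)\zeta.
\]
It has a solution with $G=0$, $z_\nu=z^*_\nu$, $r_\nu=r^*_\nu$,
$y_\nu=y(z^*_\nu)$ and $\theta_\nu=\theta(z^*_\nu)+\tO(h)$. We work in the
ball of radius $ch$ around it, in the maximum norm, with $c$ small. There
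$r_\nu=O(h^2)$, and
\[
\sum_{\nu'\ne\nu}|z_\nu-z_{\nu'}|^{-k}=\tO\big(h^{-\max(2,k)}\big).
\]
It follows that $F_\nu'=\tO(1)$ within distance $ch$ of $z_\nu$. The
right-hand side of \eqref{e1} is therefore $\tO(h^2)$. By the Cauchy
estimates it is a contraction in $p$, and we eliminate $p=\tO(h^2)$.

By \eqref{jets}, $a_\nu$ and $q_{\nu,1}$ differ from their model values by
$\tO(h^2)$. Also $q_{\nu,2}=\tO(h)$ and $\|q_\nu\|=O(1)$. The sums above
show that $F_\nu$ and $F'_\nu$ differ from their model values by
$\tO(h^2)$ near $z_\nu$. The terms with $k\geq2$ in \eqref{e3} are also
$\tO(h^2)$. So the true system differs from the model by $\tO(h^2)$ on the
ball. The model itself is $\tO(h)$ there, so its second derivative is
$\tO(h^{-1})$ on the half-ball.

Linearize the model at its solution, with
$\delta G=(\alpha,\vartheta,\upsilon)$. Evaluating all functions at
$z^*_\nu$, we get
\begin{equation}\label{lin}
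\begin{aligned}
a'\delta z_\nu&=-\alpha,\\
\delta y_\nu&=\upsilon+y'\delta z_\nu+
\sum_{\nu'\ne\nu}\frac{r^*_{\nu'}A_{\nu'}\delta y_{\nu'}}
{z^*_\nu-z^*_{\nu'}},\\
a'\,\delta r_\nu/r^*_\nu&=-\alpha'-a''\delta z_\nu
-\omega(y',A_\nu\delta y_\nu),
\end{aligned}
\end{equation}
and an explicit formula for $\delta\theta_\nu$. This system is triangular,
and the second line is a contraction because the mass is small. So the
linearization in the site variables has an inverse of norm $\tO(1)$.
Moreover, $\delta z_\nu$, $\delta y_\nu$ and $\delta r_\nu/r^*_\nu$ are
$O(\|\delta G\|)$.

The implicit function theorem now solves the true system for
$\|G\|\leq h^{3/2}$. On $S\cap V$ the solution has the form
\begin{equation}\label{T}
F=f+G+\mathcal T_h(G),\qquad\mathcal T_h(0)=\tO(h^2),
\end{equation}
and the derivative of $\mathcal T_h$ is within $\tO(h^{1/2})$ of the
operator given by \eqref{lin}. These operators are uniformly bounded. They
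depend only on the restriction of $\delta G$ to a neighbourhood of $V'$,
and their values are holomorphic and bounded on a fixed neighbourhood of
$S\cap V$. So along a subsequence they converge in norm to a compact
operator $\mathcal T$.

\medskip
{\bf Step 5: the limiting operator.} Consider
\[
\mathcal D(\xi,\delta G)=\xi-\delta G-\mathcal T\delta G
\]
on the overlaps, where $\xi$ is a holomorphic section of $f^*TM$ over $S$.
It is a compact perturbation of the \v Cech differential of a symplectic
bundle, so it has index $2n$. We show that its kernel has dimension at
most $2n+1$.

In the model, the form $\Omega(\delta F,dF)$ is holomorphic on all of $V$.
Indeed, at a site it has at most a double pole, and its two polar
coefficients vanish by the first and third lines of \eqref{lin}. Passing
to the limit, $\Omega(\delta G+\mathcal T\delta G,df)$ extends
holomorphically from $S\cap V$ to $V$. For an element of the kernel,
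$\Omega(\xi,df)$ therefore extends to $\PP^1$, and so it vanishes.

The sums in the second line of \eqref{lin} are discrete Cauchy transforms
of bounded densities, so they are equicontinuous up to $\tO(h)$. Hence the
$\delta y_\nu$ converge uniformly to a solution $Y$ of \eqref{Y}, equal to
$\xi^y-\xi^ay'/a'$ on the overlap. We get a linear map from the kernel to
$H^0(\mathcal Y)$, which has dimension $2n-2$ by Step 2. If the image is
zero, then $\xi=wf'$ on $S$. The vector field $w$ extends to each layer as
$\alpha/a'$, so it lies in the three-dimensional space $H^0(T\PP^1)$.
If $w=0$ as well, then $\alpha=0$ and $Y=0$. By \eqref{lin},
$\mathcal T\delta G=0$, and so $\delta G=0$. This proves the bound.

Thus the cokernel of $\mathcal D$ has dimension at most one. By the
holomorphic extension above, the functional
$\chi\mapsto\oint_{\partial S}\Omega(\chi,df)$ vanishes on its image. Fix
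a cocycle $\chi$ on which this functional is nonzero.

\medskip
{\bf Step 6: the rational curve.} Consider the equation
\[
u=F+\tau\chi
\]
on the overlaps, where $u\colon S\to M$ is holomorphic and close to $f$,
and $\tau\in\C$. By Step 5 its linearization has a right inverse bounded
independently of $h$. By \eqref{T}, it has a solution with $u-f$, $G$ and
$\tau$ of size $\tO(h^2)$.

Combine this equation with \eqref{e1}--\eqref{e3}. The full system is
holomorphic and $\tO(1)$ on a ball of radius comparable to $h$. Reversing
the eliminations in Step 4 bounds its right inverse by $\tO(h^{-2})$. So
for small $h$, Lemma \ref{refine} applies with $C=h^{-5}$.

Use it to attach all the remaining pieces listed in \eqref{plan}. Order
the rounds by the Steinitz lemma. The flux after any number of links is
given by \eqref{stokes}, so each link is available when it is needed. At
the end of each list the flux is minus the period of the cap. By
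Proposition \ref{pieces}, every cap in the final solution has zero
mismatch.

Finally, apply Stokes' formula to the sphere with the holes removed. It
gives
\[
\per[f]-\sum\phi_\nu=
\pm\tau\Big(\oint_{\partial S}\Omega(\chi,df)+o(1)\Big).
\]
By \eqref{total}, $\tau=0$. All the holomorphic pieces now agree along
their common circles, which are identified by M\"obius maps. They define a
holomorphic map $\PP^1\to M$, and on $K$ it tends to $f$ as $h\to0$.
Together with Proposition \ref{sphere}, this proves Theorem \ref{main}.
\qed

\begin{thebibliography}{KOS}
\small

\bibitem[AF]{AF} A. Alarc\'on, F. Forstneri\v c, {\em Oka-1 manifolds},
arXiv:2303.15855.

\bibitem[AC]{AC} E. Amerik, S. Cantat, {\em Parabolic automorphisms of
hyperk\"ahler manifolds: orbits and Betti maps}, preprint, 2025.

\bibitem[AV]{AV} E. Amerik, M. Verbitsky, {\em Rational curves on
hyperk\"ahler manifolds}, IMRN (2015); {\em Collections of parabolic
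orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler
geometry}, IMRN (2020).

\bibitem[BW]{BW} O. Benoist, O. Wittenberg, {\em The tight approximation
property}, J. Reine Angew. Math. 776 (2021).

\bibitem[BDV]{BDV} F. Bogomolov, R. D\'eev, M. Verbitsky, {\em Sections of
Lagrangian fibrations on holomorphically symplectic manifolds and
degenerate twistorial deformations}, Adv. Math. 405 (2022).

\bibitem[BD]{BD} C. Bonatti, L. D\'\i az, {\em Persistent nonhyperbolic
transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem[Bo]{Bo} S. Boucksom, {\em Le c\^one k\"ahl\'erien d'une
vari\'et\'e hyperk\"ahl\'erienne}, C. R. Acad. Sci. Paris 333 (2001).

\bibitem[CMP]{CMP} F. Charles, G. Mongardi, G. Pacienza, {\em Families of
rational curves on holomorphic symplectic varieties and applications to
0-cycles}, Compositio Math. 160 (2024).

\bibitem[CGL]{CGL} X. Chen, F. Gounelas, C. Liedtke, {\em Curves on K3
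surfaces}, Duke Math. J. 171 (2022).

\bibitem[CL]{CL} X. Chen, J. Lewis, {\em Density of rational curves on K3
surfaces}, Math. Ann. 356 (2013).

\bibitem[Do]{Do} S. Donaldson, {\em The approximation of instantons},
Geom. Funct. Anal. 3 (1993).

\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture},
arXiv:2610.12277.

\bibitem[F1]{F1} F. Forstneri\v c, {\em Stein manifolds and holomorphic
mappings}, 2nd ed., Springer, 2017.

\bibitem[F2]{F2} F. Forstneri\v c, {\em Mergelyan's and Arakelian's
theorems for manifold-valued maps}, Moscow Math. J. 19 (2019).

\bibitem[Go]{Go} A. Gournay, {\em A Runge approximation theorem for
pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).

\bibitem[KV]{KV} L. Kamenova, M. Verbitsky, {\em Lagrangian fibrations on
hyperk\"ahler manifolds have no multiple fibers in codimension one},
arXiv:2609.14804.

\bibitem[KOS]{KOS} Y.-J. Kim, K. Oguiso, E. Shinder, {\em Obstructions for
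codimension one multiple fibers of Lagrangian and Calabi--Yau
fibrations}, arXiv:2608.10102.

\bibitem[Ma]{Ma} E. Markman, {\em A survey of Torelli and monodromy
results for holomorphic-symplectic varieties}, in: Complex and
differential geometry, Springer, 2011.

\bibitem[Mat]{Mat} D. Matsushita, {\em Equidimensionality of Lagrangian
fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7
(2000); {\em On deformations of Lagrangian fibrations}, in: K3 surfaces
and their moduli, Birkh\"auser, 2016.

\bibitem[OA1]{OA1} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture},
preprint, 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, {\em Projective-space bases of Lagrangian
fibrations}, preprint, 2026, github.com/openai/math.

\bibitem[Ra]{Ra} M. Ratner, {\em Raghunathan's topological conjecture and
distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sh]{Sh} N. Shah, {\em Uniformly distributed orbits of certain
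flows on homogeneous spaces}, Math. Ann. 289 (1991).

\bibitem[V1]{V1} M. Verbitsky, {\em Mapping class group and a global
Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013);
erratum, ibid. 169 (2020).

\bibitem[V2]{V2} M. Verbitsky, {\em Ergodic complex structures on
hyperk\"ahler manifolds}, Acta Math. 215 (2015); erratum,
arXiv:1708.05802.

\end{thebibliography}

\end{document}
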